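# Sharp Hölder thresholds for linearly degenerate systems with two wave speeds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Cauchy problem for one-dimensional systems of conservation laws with two wave speeds. If both speeds are linearly degenerate, every weak solution in $C^\alpha$ with $\alpha>3-2\sqrt2$ conserves all entropies and is determined by its initial data. For analytic $2\times2$ systems whose wave curves have nonzero curvature, both statements fail at $\alpha=3-2\sqrt2$, even for constant data. If one speed is linearly degenerate and the other is genuinely nonlinear, the critical exponent is $\frac18$. Rigidity follows from a bootstrap on the entropy production in thin characteristic strips, and non-uniqueness from convex integration.

## 1. Introduction

We study the Cauchy problem on $[0,T]\times\mathbb T$, $\mathbb T=\mathbb R/2\pi\mathbb Z$,

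$$\partial_tU+\partial_xF(U)=0,\qquad U(0,x)=U^0(x),\tag{1.1}$$

where $F$ is smooth on an open set $\mathcal U\subset\mathbb R^n$. We assume that the system has *two wave speeds*: $DF$ is diagonalizable and has exactly two eigenvalues $\lambda_1<\lambda_2$, of constant multiplicities $n_1,n_2$.

By a theorem of Boillat [3] (see also [19, Ch. 3]), the eigenspaces of a multiple eigenvalue form an integrable distribution, along which the eigenvalue is constant. Hence there are local coordinates $w=(w_1,w_2)\in\mathbb R^{n_1}\times\mathbb R^{n_2}$, the Riemann invariants, in which $\partial_iF=\lambda_i\partial_iU$. Here $\partial_i$ is the gradient in $w_i$. The $i$-th field is *linearly degenerate* if $\partial_i\lambda_i\equiv0$. It is *genuinely nonlinear* if $n_i=1$ and $\partial_i\lambda_i$ never vanishes.

**Definition 1.1 (Weak solution).** A weak solution of (1.1) of class $C^\alpha$ is a map $U\in C^\alpha([0,T]\times\mathbb T;\mathcal U)$ which takes the initial data and solves the equation in the sense of distributions.

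An *entropy pair* $\omega=(\eta,\psi)$ is a smooth solution of $\partial_i\psi=\lambda_i\partial_i\eta$, $i=1,2$. An *$i$-characteristic* is a $C^1$ curve with $\gamma'(t)=\lambda_i(U(t,\gamma(t)))$. A classical solution is unique, conserves every entropy, and has $w_i$ constant along $i$-characteristics. We ask for which $\alpha$ weak solutions keep these properties.

Linear degeneracy excludes compressive shocks, so one may hope that it also gives uniqueness. Mao and Qu [15] disproved this for a linearly degenerate Lamé system with two wave speeds. They constructed non-unique solutions with gradients in $C^\alpha$, for $\alpha<\frac1{60}$ in three dimensions and $\alpha<\frac1{30}$ in two. In [16] they obtained non-unique $C^1$ solutions of planar elastodynamics under a null condition. In one dimension, Chen, Vasseur and Yu [5] constructed non-unique continuous solutions of $2\times2$ systems with curved wave curves, including the linearly degenerate ones. Their result gives no Hölder exponent.

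These constructions go back to De Lellis and Székelyhidi [9]. For the incompressible Euler equations, energy conservation has the sharp exponent $\frac13$, by Constantin–E–Titi [7] and Isett [14]; see also [4], and [17] for compressible flows. The condition $\alpha>\frac13$ gives entropy conservation for general systems of conservation laws [2, 13]. Uniqueness is known for $\alpha>\frac12$, under a one-sided bound by Ghoshal–Jana–Koumatos [10], and for small solutions of genuinely nonlinear $2\times2$ systems by Cheng–Faile–Krupa [6]. For scalar laws, continuity alone suffices for entropy conservation [1, 8].

We determine the critical exponent for systems with two speeds and a linearly degenerate field. It is the same for uniqueness and for entropy conservation, and it is smaller than $\frac13$.

### 1.1. Main results

Throughout, one field is linearly degenerate, and we put

$$\alpha_*=\begin{cases}3-2\sqrt2=0.1715\ldots&\text{if the other field is linearly degenerate},\\[2pt] \frac18&\text{if the other field is genuinely nonlinear}.\end{cases}$$

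**Theorem 1.2.** *Let $\alpha>\alpha_*$, and let $U$ be a weak solution of (1.1) of class $C^\alpha$. Then:*

1. *$\partial_t\eta(U)+\partial_x\psi(U)=0$ for every entropy pair;*
2. *$w_i(U)$ is constant along every $i$-characteristic, $i=1,2$;*
3. *no other weak solution of class $C^\alpha$ has the same initial data.*

No smallness, entropy inequality or one-sided bound is assumed.

For the converse let $n=2$, and let $r_i,l_i$ be right and left eigenvectors with $l_i\cdot r_j=\delta_{ij}$. We use the condition

$$l_2\cdot D^2F(r_1,r_1)\ne0,\qquad l_1\cdot D^2F(r_2,r_2)\neq0\qquad\text{at }\bar U.\tag{1.2}$$

For $i\neq j$ we have $l_j\cdot D^2F(r_i,r_i)=(\lambda_i-\lambda_j)\,l_j\cdot(r_i\cdot\nabla)r_i$. So (1.2) is the condition of [5] that both wave curves through $\bar U$ have nonzero curvature. Linear systems show that some such condition is needed.

**Theorem 1.3.** *Let $n=2$, let $F$ be real analytic near $\bar U$, and assume (1.2). Let $0<\alpha\le3-2\sqrt2$ if both fields are linearly degenerate, and $0<\alpha<\frac18$ otherwise. Then (1.1) with $U^0\equiv\bar U$ has infinitely many non-constant weak solutions of class $C^\alpha$. They can be taken arbitrarily close to $\bar U$ in $C^\alpha$, and equal to $\bar U$ near $t=0$ and $t=T$. None of them conserves an entropy that is strictly convex on a convex set containing its range.*

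In the totally linearly degenerate case the two theorems leave no exponent undecided. The basic example is the Born–Infeld, or timelike minimal surface, equation

$$\partial_t\frac{u_t}{\sqrt{1+u_x^2-u_t^2}}=\partial_x\frac{u_x}{\sqrt{1+u_x^2-u_t^2}},\qquad 1+u_x^2-u_t^2>0.\tag{1.3}$$

**Corollary 1.4.** *Weak solutions $u\in C^{1,\alpha}$ of (1.3) with periodic gradient are determined by their Cauchy data if and only if $\alpha>3-2\sqrt2$. For $\alpha\le3-2\sqrt2$, uniqueness fails for the data of every affine solution with $u_t^2\neq u_x^2$.*

Adding dummy variables gives the same non-uniqueness for the timelike minimal surface equation in every dimension. Our rigidity theorem is one-dimensional, and it does not cover the Lamé system of [15]. We also leave open the endpoint $\alpha=\frac18$.

We now explain why the two halves meet. In convex integration, a wave of amplitude $\varepsilon_q$ and frequency $\mu_{q+1}$ removes an error of size $\varepsilon_q^2$ and frequency $\mu_q$. It leaves an error $\varepsilon_q\mu_q/\mu_{q+1}$, because its amplitude is not transported along characteristics. With $\mu_{q+1}=\mu_q^z$ and $\varepsilon_q=\mu_{q+1}^{-\alpha}$, the iteration closes if $2\alpha z^2-(1+\alpha)z+1\le0$.

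For the Euler equations this error can be reduced. Here it cannot. Suppose that the entropy production in cells of size $h$ is $O(h^{1+2a})$. Then $w_i$ has Hölder exponent $\beta=\alpha/(1+\alpha-2a)$ along its own characteristics. The production is essentially quadratic in this variation, so $a$ improves towards $\beta$. The improvement can stop only at a root of $2a^2-(1+\alpha)a+\alpha$. Both quadratics have the discriminant $(1+\alpha)^2-8\alpha$, which vanishes at $3-2\sqrt2$.

Several tools are borrowed. Entropies with characteristic data and Riemann's method are classical [19]. Step 1 of Lemma 3.4 adapts a sign argument of Dafermos [8]. The telescoping in Section 4 follows Young integration and the sewing lemma [12]. The time localization in Section 5 is a linear version of Isett's gluing [14], in the spirit of Giri–Radu [11]. The building blocks carry the geometric optics expansion used in [5] to third order.

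### 1.2. Organization of the paper

Section 2 states two inductive propositions, one for each theorem. The first is proved in Sections 3 and 4, and the second in Sections 5 and 6. Section 7 deduces the main theorems. The appendices contain the Gevrey estimates and the examples.

## 2. Outline of the induction schemes

Reflecting $x$ if necessary, we assume that the first field is linearly degenerate.

### 2.1. Induction on the entropy production

Fix a weak solution of class $C^\alpha$, with $\alpha\le\frac14$, and an interior point $P_0$. Let $Q=Q_1\times Q_2$ be a product of small closed balls centred at $w(U(P_0))$. We write $w$ also for $w(U(t,x))$. In Sections 2.1, 3 and 4, all lengths are small, and all sets lie in a neighbourhood of $P_0$ which may be shrunk finitely many times.

For an entropy pair $\omega$ on $Q$ and a compactly supported $\varphi\in BV$, put

$$\mathcal P_\omega(\varphi)=-\int\eta\,d(\partial_t\varphi)-\int\psi\,d(\partial_x\varphi),\qquad \mathcal P_\omega(E)=\mathcal P_\omega(\mathbf 1_E).$$

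This is the entropy production. It vanishes for constant pairs and for the components of $(U,F)$. We also put

$$M_m(E)=\sup\{|\mathcal P_\omega(E)|:\|\omega\|_{C^m(Q)}\le1\}.$$

If $E=\{t_0\le t\le t_1,\ \gamma_-(t)\le x\le\gamma_+(t)\}$ with Lipschitz $\gamma_\pm$, then

$$\mathcal P_\omega(E)=\Big[\int_{\gamma_-}^{\gamma_+}\eta\,dx\Big]_{t=t_0}^{t=t_1}+\int_{t_0}^{t_1}\big[\psi-\gamma'\eta\big]_{\gamma=\gamma_-}^{\gamma=\gamma_+}\,dt.\tag{2.1}$$

The *duration* of $E$ is $t_1-t_0$, its *width* is $\max(\gamma_+-\gamma_-)$, and its *base* is its section at $t_0$. We call $E$ an *$i$-strip* if $\gamma_\pm$ are $i$-characteristics.

Characteristics exist by Peano's theorem, but need not be unique. The maximum and the minimum of two $i$-characteristics are again $i$-characteristics. Hence every point of an $i$-strip lies on an $i$-characteristic which stays in the strip for its whole duration.

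**Definition 2.1.** Let $0<a\le b\le\frac12$. We say that $H(a,b)$ holds if, for some $m\ge2$,

$$M_m(S)\lesssim h\tau^{2a}+\tau h^{2b}$$

whenever $h\le\tau$ and $S$ is a 1-strip of duration at most $\tau$ and width at most $h$.

Clearly $H(a,b)$ implies $H(a,a)$. Cutting strips in time shows that $H(a,a)$ follows from its special case $\tau=h$.

**Proposition 2.2 (Inductive proposition for rigidity).** *Assume $H(a,b)$ with $\alpha\le a\le b<\frac12$.*

*(i) Put $\bar a=\min\big\{\frac{\alpha}{1+\alpha-2a},\ a+\frac\alpha2,\ \frac a{1-a}\big\}$. Then $H(a',a')$ holds for all $a'<\min\{\bar a,\frac12\}$. If $\bar a>\frac12$, every $\mathcal P_\omega$ vanishes near $P_0$.*

*(ii) If the second field is genuinely nonlinear, then $H(a',b')$ holds whenever $0<a'\le b'<\frac12$ and*

$$a'<\min\Big\{\frac{\alpha}{1+\alpha-2b},\ a+\frac\alpha2\Big\},\qquad b'<\frac a{1-a},\qquad 2b'<2b+\alpha(1-2b').$$

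### 2.2. Induction on the Reynolds error

Now assume the hypotheses of Theorem 1.3. To reach the endpoint we may lose only a constant factor at each step. We therefore use the Gevrey norms

$$\|f\|_\mu=\sum_{j\ge0}\frac{\max_{|\beta|=j}\|\partial_{t,x}^\beta f\|_{L^\infty}}{\mu^j(j!)^2}.$$

We write $f=O_\mu(Y)$ if $\|f\|_{C\mu}\le CY$, where $C$ depends only on $F$ and $\bar U$. The rules for this notation are collected in Appendix A.

**Definition 2.3.** An *approximate solution* is a smooth pair $(\Psi,R)$ on $\mathbb R^2$ such that $\Psi-\bar Ux$ is $2\pi$-periodic in $x$ and

$$\partial_t\Psi+F(U)=R,\qquad U:=\partial_x\Psi.$$

It is *at rest outside $I$* if $U=\bar U$ and $R=0$ for $t\notin I$.

We write $I+\delta$ for the $\delta$-neighbourhood of an interval $I$.

**Proposition 2.4 (Inductive proposition for non-uniqueness).** *There are $\varrho,\varepsilon_*>0$ and $K\ge1$ with the following property. Let $0<\varepsilon\le\varepsilon_*$ and $\mu\ge1$. Let $\Lambda\ge\varepsilon^{-1}$ if both fields are linearly degenerate, and $\Lambda=\varepsilon^{-4}$ otherwise. Suppose that $(\Psi,R)$ is at rest outside a bounded interval $I$, and*

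$$\|U-\bar U\|_\mu\le\varrho,\qquad\|R\|_\mu\le\varrho\varepsilon^2.$$

*Then there are an approximate solution $(\Psi',R')$, at rest outside $I+3/\mu$, and a function $J(t)$ such that*

$$\|U'-U\|_{K\Lambda\mu}\le K\varepsilon,\qquad\|R'\|_{K\Lambda\mu}\le K\Big(\varepsilon^4+\frac\varepsilon\Lambda\Big),\qquad|\Psi'-\Psi-J|\le\frac{K\varepsilon^2}{\mu}.$$

## 3. Estimates along the characteristics

### 3.1. Construction of the entropy pairs

Put $G_i=\psi-\lambda_i\eta$. This is the flux in (2.1) across an $i$-characteristic. We have $\eta=(G_1-G_2)/(\lambda_2-\lambda_1)$, and $\omega$ is an entropy pair exactly when

$$\partial_iG_i=-\eta\,\partial_i\lambda_i,\qquad i=1,2.$$

Thus $G_1$ is an arbitrary function of $w_2$. Then $G_2$ solves a linear ordinary differential equation in $w_2$, or is independent of $w_2$ if the second field is linearly degenerate. Consequently, given $\xi\in Q$ and smooth $g_1,g_2$, there is exactly one entropy pair with

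$$G_1(\xi_1,\cdot)=g_1,\qquad G_2(\cdot,\xi_2)=g_2,\qquad\text{and}\qquad\|\omega\|_{C^m}\lesssim\|g_1\|_{C^m}+\|g_2\|_{C^m}.\tag{3.1}$$

Fix $i$, let $j=3-i$, and let $s\in Q_i$. Denote by $\omega[s,g]$ the pair with $G_i=0$ on $\{w_i=s\}$ and $G_j=g(w_i)$ on $\{w_j=\xi_j\}$.

- If the $i$-th field is linearly degenerate, then $G_i\equiv0$ and $\omega[s,g]=g(w_i)\,\omega[s,1]$.
- If it is genuinely nonlinear, then $i=2$, $G_1=g(w_2)$, and
$$G_2=-\int_s^{w_2}\eta\,\partial_2\lambda_2\,dw_2.\tag{3.2}$$
So $g=O(|w_2-s|^l)$ implies $\omega=O(|w_2-s|^l)$ and $G_2=O(|w_2-s|^{l+1})$.

Two pairs will be used often:

$$\omega^0=\omega[s,c],\qquad\omega^1=\omega[s,c\,e\cdot(w_i-s)].$$

Here $e$ is a unit vector and $c=(-1)^i(\lambda_2-\lambda_1)(\xi)$. We take $Q$ so small that $\frac12\le\eta^0\le2$. In the linearly degenerate case, $\eta^1=e\cdot(w_i-s)\,\eta^0$. In the genuinely nonlinear case we take $e=1$. Then $\eta^1=0$ on $\{w_2=s\}$, and we may assume $\frac12\le\partial_2\eta^1\le2$.

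**Lemma 3.1.** *Let $m\ge2$, $\|\omega\|_{C^{m+1}}\le1$ and $\xi\in Q$. There are entropy pairs $\omega_i^s$, $s\in Q_i$, such that $\mathcal P_\omega=\mathcal P_{\omega_1^{\xi_1}}+\mathcal P_{\omega_2^{\xi_2}}$ and*

$$\|\omega_i^s-\omega_i^{s'}\|_{C^m}\lesssim|s-s'|,\qquad|\omega_i^s|\lesssim|w_i-s|^2.$$

*The flux $G_i$ of $\omega_i^s$ is zero if the $i$-th field is linearly degenerate, and is $O(|w_i-s|^3)$ otherwise.*

*Proof.* Subtract constants and components of $(U,F)$ so that $\eta,\psi,\nabla\eta$ vanish at $\xi$. Then $\nabla\psi$ vanishes there too, so the data $g_1,g_2$ vanish to second order. Put $\omega_i^s=\omega[s,g_j-T_sg_j]$, where $T_s$ is the first-order Taylor polynomial at $s$.

Only the Lipschitz bound needs comment. On $\{w_j=\xi_j\}$, the datum of $\omega_i^s-\omega_i^{s'}$ is an affine function of size $O(|s-s'|)$. On $\{w_i=s\}$, its datum is $-G_i$ of $\omega_i^{s'}$. This function is bounded in $C^{m+1}$ and vanishes on $\{w_i=s'\}$. Now apply (3.1). ∎

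In particular $H(\alpha,\alpha)$ holds. Indeed, take for $\xi$ a value of $w$ on a strip of size $h$. Then $|\omega_i^{\xi_i}|\lesssim h^{2\alpha}$ on that strip.

### 3.2. Entropy production in general sets

**Lemma 3.2.** *Let $a>0$. Suppose that $M_m(S)\lesssim h^{1+2a}$ for all 1-strips of duration and width at most $h$. Then, for $\|\omega\|_{C^m}\le1$, $\varphi\in BV$ and all small $h$,*

$$|\mathcal P_\omega(\varphi)|\lesssim h^{2a}\|D\varphi\|+h^{2a-1}\|\varphi\|_{L^1}.\tag{3.3}$$

*Here $\|D\varphi\|$ is the total variation. If $a>\frac12$, then $\mathcal P_\omega=0$.*

*Proof.* Start from a 1-strip around $P_0$ whose duration and base length equal $\tau_0$. Halve its time interval, and split each half by a 1-characteristic issuing from the midpoint of its base. Repeat this procedure. The tiles of generation $p$ have duration $\tau_p=2^{-p}\tau_0$.

Characteristic slopes in such a tile differ by $O(\tau_p^\alpha)$. So the ratio of section length to duration changes by $O(\tau_p^\alpha)$ from one generation to the next. It stays in $[\frac12,\frac32]$ if $\tau_0$ is small. Each tile therefore has area $\sim\tau_p^2$, and diameter and perimeter $\lesssim\tau_p$.

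Let $\varphi_p$ be obtained by averaging $\varphi$ on the tiles of generation $p$. The Poincaré inequality on balls of radius $C\tau_p$ gives

$$\|\varphi_p-\varphi\|_{L^1}\lesssim\tau_p\|D\varphi\|,\qquad\|D\varphi_p\|\lesssim\|D\varphi\|.$$

So $D\varphi_p\rightharpoonup D\varphi$ as measures, and $\mathcal P_\omega(\varphi_p)\to\mathcal P_\omega(\varphi)$. The hypothesis gives

$$|\mathcal P_\omega(\varphi_p)|\lesssim\tau_p^{2a-1}\|\varphi\|_{L^1},\qquad|\mathcal P_\omega(\varphi_{p+1}-\varphi_p)|\lesssim\tau_p^{2a}\|D\varphi\|.$$

Summing from the generation with $\tau_p\sim h$ proves (3.3). For $a>\frac12$, let $h\to0$. ∎

### 3.3. The linearly degenerate field

**Lemma 3.3.** *Let the $i$-th field be linearly degenerate, and let $0<\sigma\le1$. Suppose that $M_m(S)\lesssim h^{1+\alpha}$ for all $i$-strips of width at most $8h$ and duration at most $h^\sigma$. Then:*

*(a) an $i$-strip of base length at most $h$ and duration at most $h^\sigma$ has width at most $8h$;*

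*(b) $w_i$ has Hölder exponent $\alpha/\sigma$ along all $i$-characteristics, with a uniform constant.*

*Proof.* The pairs $\omega^0,\omega^1$ have no flux across $i$-characteristics. By (2.1), as long as the width is at most $8h$, the integrals of $\eta^0$ and $\eta^1$ over the sections change by $O(h^{1+\alpha})$. Since $\frac12\le\eta^0\le2$, the width stays below $4h+O(h^{1+\alpha})$. This proves (a).

For (b), let $\gamma$ be the left side of a strip of base length $h$, and let $s$ be the initial value of $w_i$ on $\gamma$. The integral of $\eta^1$ is initially $O(h^{1+\alpha})$, and it remains so for a time $h^\sigma$. On the other hand,

$$\int\eta^1dx=e\cdot\big(w_i(t,\gamma(t))-s\big)\int\eta^0dx+O(h^{1+\alpha}),\qquad\int\eta^0dx\ge\frac h4.$$

As $e$ is arbitrary, $w_i$ varies by $O(h^\alpha)$ on $\gamma$ during the time $h^\sigma$. ∎

### 3.4. The genuinely nonlinear field

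**Lemma 3.4.** *Let the second field be genuinely nonlinear, and assume (3.3) with $\alpha\le a\le\frac12$. There are $\theta\in[\alpha,a]$, arbitrarily close to $a$, such that $w_2\in C^\theta$ and $w_2$ has Hölder exponent $\theta/(1-\theta)$ along all 2-characteristics. If every $\mathcal P_\omega$ vanishes, then $w_2$ is constant along them.*

*Proof.* Change the sign of $w_2$, if necessary, so that $\partial_2\lambda_2>0$. Suppose that $w_2\in C^\theta$ with $\alpha\le\theta\le a$; this holds for $\theta=\alpha$. Put

$$\sigma=\max\{1+\theta-2a,\ 1-\theta-\tfrac\alpha2\}\in[\theta,1-\theta].$$

*Step 1: $w_2$ has exponent $\theta/\sigma$ along 2-characteristics.* Let $\gamma$ be a 2-characteristic. After a translation in time, consider it for $0\le t\le h^\sigma$. Put $y(t)=w_2(t,\gamma(t))$ and $s=y(0)$. Let $\gamma_\pm$ solve

$$\gamma_\pm'=\lambda_2\big(w_1(t,\gamma_\pm),y(t)\big),\qquad\gamma_\pm(0)=\gamma(0)\pm h.$$

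Let $L$ be a large constant. We work on the maximal interval on which $h/8\le|\gamma_\pm-\gamma|\le8h$ and $|y-s|\le Lh^\theta$. By (3.3), the regions between $\gamma$ and $\gamma_\pm$ have $M_m\lesssim h^{\sigma+2a}\le h^{1+\theta}$.

Write $w^\pm$ for the value of $w$ on $\gamma_\pm$. The flux $\psi-\gamma_\pm'\eta$ across $\gamma_\pm$ exceeds the flux across $\gamma$ by

$$\Phi_\pm=\int_y^{w_2^\pm}\big(\lambda_2(w_1^\pm,v)-\lambda_2(w_1^\pm,y)\big)\,\partial_2\eta(w_1^\pm,v)\,dv+G_2(w_1^\pm,y)-G_2\big(w_1(t,\gamma),y\big).$$

For $\omega^0$, formula (3.2) gives $|\partial_1G_2|\lesssim|w_2-s|$. Hence $|\Phi_\pm|\lesssim h^{2\theta}+Lh^{\theta+\alpha}$. As $\sigma\ge1-\theta-\frac\alpha2$, the time integral of this is $o(h)$. By (2.1), the distances $|\gamma_\pm-\gamma|$ stay in $[h/5,5h]$.

For $\omega^1$, the integral in $\Phi_\pm$ is nonnegative, and $|\partial_1G_2|\lesssim|w_2-s|^2$. Hence $\Phi_\pm\ge-CL^2h^{2\theta+\alpha}$, and the time integral of this bound is $o(h^{1+\theta})$. For small $h$, formula (2.1) gives

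$$\int_\gamma^{\gamma_+}\eta^1dx\le Ch^{1+\theta},\qquad\int_{\gamma_-}^\gamma\eta^1dx\ge-Ch^{1+\theta},$$

with $C$ independent of $L$. On both segments $|w_2-y|\lesssim h^\theta$. The first inequality therefore bounds $y-s$ from above, and the second bounds it from below. So $|y-s|\le C'h^\theta$. With $L=2C'$, the maximal interval is all of $[0,h^\sigma]$.

*Step 2: $w_2\in C^{\theta'}$ with $\theta'=\theta/(\theta+\sigma)$.* Note that

$$\theta'\le\frac{\theta}{1-2(a-\theta)}\le a.$$

Suppose that the values of $w_2$ at two simultaneous points at distance $h$ differ by $D\ge Lh^{\theta'}$, with $L$ large. By the symmetry $(t,x)\mapsto(-t,-x)$, we may assume that the left value is the larger. Let $s$ be the mean of the two values, and issue 2-characteristics from both points.

Fix a constant $C_0$. During the time $C_0h/D$, Step 1 shows that $w_2$ varies on each curve by at most $C(C_0h/D)^{\theta/\sigma}$. This is less than $D/4$ for large $L$. So the two curves do not meet.

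By (3.2), the flux of $\omega^0$ is at least $c_1D$ on the right curve and at most $-c_1D$ on the left one, with $c_1>0$. As long as the width is at most $8h$, (2.1) and (3.3) give

$$0<\int\eta^0dx\le2h-2c_1Dt+C(t+h)h^{2a}\le3h-c_1Dt.$$

Thus the width stays below $6h$, and we reach a contradiction by taking $C_0=3/c_1$. This proves the spatial Hölder bound. The bound in time follows from it and from Step 1.

*Step 3.* The map $\theta\mapsto\theta'$ is continuous, and $\theta<\theta'\le a$ for $\theta<a$. So finitely many iterations bring $\theta$ arbitrarily close to $a$. Since $\sigma\le1-\theta$, Step 1 gives the exponent $\theta/(1-\theta)$.

If every $\mathcal P_\omega$ vanishes, we may take $a=\frac12$ and $\theta>\frac12-\frac\alpha4$. Step 1 then works with $\sigma=1-\theta-\frac\alpha2<\theta$. A Hölder exponent greater than one forces $w_2$ to be constant along the curve. ∎

## 4. Estimates on the new entropy production

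This section proves Proposition 2.2. Fix $\omega$ with $\|\omega\|_{C^{m+1}}\le1$. Given a 1-strip, we apply Lemma 3.1 with $\xi$ a value of $w$ on it, and write $\mathcal P_i^s=\mathcal P_{\omega_i^s}$.

Suppose that a set $E$ is subdivided successively into pieces $E_{p,l}$, $0\le p\le N$, with $E_{0,1}=E$. Suppose also that $w_i$ oscillates by at most $o_p$ on each piece of generation $p$. Let $s_{p,l}$ be a value of $w_i$ on $E_{p,l}$, and put $s=s_{0,1}$. On each piece we replace the level of its parent by its own level. Additivity and Lemma 3.1 give

$$|\mathcal P_i^s(E)|\lesssim\sum_{p=1}^No_{p-1}\sum_lM_m(E_{p,l})+\sum_l|\mathcal P_i^{s_{N,l}}(E_{N,l})|.\tag{4.1}$$

### 4.1. Estimates on short strips

Since $H(a,a)$ holds, so does (3.3). Put

$$(\theta_i,\beta_i)=\Big(\alpha,\frac\alpha{1+\alpha-2a}\Big)\quad\text{or}\quad(\theta_i,\beta_i)=\Big(\theta,\frac\theta{1-\theta}\Big),$$

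according as the $i$-th field is linearly degenerate or genuinely nonlinear. Here $\theta$ comes from Lemma 3.4. Then $w_i\in C^{\theta_i}$, and $w_i$ has exponent $\beta_i$ along $i$-characteristics. In the first case this follows from Lemma 3.3 with $\sigma=1+\alpha-2a$. In both cases

$$1+\theta_i-2a\le\theta_i/\beta_i\le1.\tag{4.2}$$

**Lemma 4.1.** *Let $S$ be a 1-strip of duration and width at most $2\ell$, and let $s$ be a value of $w_i$ on $S$. Then*

$$|\mathcal P_i^s(S)|\lesssim|\log\ell|\,\big(\ell^{1+2\beta_i}+\ell^{1+2a+\theta_i}\big).$$

*Proof.* Enclose $S$ in an $i$-strip with the same time interval and base length $C\ell$. Bisect the base repeatedly. Through each new point draw an $i$-characteristic inside the strip of the previous generation. Intersecting the resulting strips with $S$ gives the pieces $E_{p,l}$.

Put $h_p=2^{-p}\ell$, and stop at the last $N$ with $h_N\ge\ell^{\beta_i/\theta_i}$. Each point of a piece is joined to the base of its strip by an $i$-characteristic. Hence

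$$o_p\lesssim h_p^{\theta_i}+\ell^{\beta_i}\lesssim h_p^{\theta_i}.$$

The pieces of generation $p$ have total area $O(\ell^2)$ and total perimeter $O(\ell^2/h_p)$. By (3.3) with $h=h_p$, the $p$-th term in (4.1) is $O(\ell^2h_p^{\theta_i+2a-1})$. This bound is monotone in $p$. It equals $\ell^{1+2a+\theta_i}$ at $p=0$, and it is $O(\ell^{1+2\beta_i})$ at $p=N$ by (4.2). There are $O(|\log\ell|)$ terms.

The boundaries of the final pieces consist of parts of $\partial S$ and arcs of $i$-characteristics. By Lemma 3.1, the former contribute $O(\ell o_N^2)=O(\ell^{1+2\beta_i})$. The latter contribute nothing in the linearly degenerate case. In the other case they contribute $O(2^N\ell o_N^3)$, and $2^No_N\lesssim\ell h_N^{\theta-1}\lesssim1$. ∎

*Proof of Proposition 2.2(i).* Add the estimates for $i=1,2$, taking $\theta$ close to $a$. We obtain $M_{m+1}(S)\lesssim\ell^{1+2a'}$ for every $a'<\bar a$. This gives $H(a',a')$ if $a'<\frac12$. If $\bar a>\frac12$, apply Lemma 3.2 with $a'>\frac12$. ∎

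### 4.2. Estimates on long strips

*Proof of Proposition 2.2(ii).* Put

$$\beta=\min\Big\{2a,\frac\alpha{1+\alpha-2b}\Big\},\qquad\sigma=\frac\alpha\beta\le1.$$

Note that $a'<\beta$, because $a+\frac\alpha2\le2a$. By $H(a,b)$, a 1-strip of width at most $8h$ and duration at most $h^\sigma$ has

$$M_m\lesssim h^{1+2a\sigma}+h^{\sigma+2b}\lesssim h^{1+\alpha}.$$

So Lemma 3.3 applies to the first field with this $\sigma$. Let $S$ be a 1-strip of duration at most $\tau$ and width at most $h\le\tau$.

*The first family.* Bisect the base of $S$ repeatedly and cut along 1-characteristics. Put $h_p=2^{-p}h$. Let $N$ be the last index with $h_N\ge\tau^{1/\sigma}$, or $N=0$ if there is none. By Lemma 3.3, the strips of generation $p$ have width at most $8h_p$, and $o_p\lesssim h_p^\alpha+\tau^\beta$. In particular $o_N\lesssim\tau^\beta$.

The final strips have no flux across their sides. So (4.1) and $H(a,b)$ give

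$$|\mathcal P_1^{\xi_1}(S)|\lesssim h\tau\sum_{p=1}^N\big(h_p^{\alpha+2b-1}+h_p^\alpha\tau^{2a-1}\big)+h\tau^{2\beta}.$$

If $N\ge1$, then $h_N^{\alpha+2b-1}\le h_N^{2\alpha-\sigma}\lesssim\tau^{2\beta-1}$. Therefore

$$|\mathcal P_1^{\xi_1}(S)|\lesssim|\log\tau|\big(h\tau^{2\beta}+h\tau^{2a+\alpha}+\tau h^{2b+\alpha}\big)\lesssim h\tau^{2a'}+\tau h^{2b'}.$$

*The second family.* We have $b'<\min\{\frac a{1-a},\frac12\}\le\frac{3a}2$. So we can choose $\theta$ in Lemma 3.4 with $b'<\frac\theta{1-\theta}$ and $2b'<2a+\theta$.

Bisect $S$ repeatedly in time. Put $\tau_p=2^{-p}\tau$, and stop when $h\le\tau_N<2h$. The oscillation of $w_2$ on the pieces is $O(\tau_p^\theta)$. We use $H(a,b)$ in (4.1), and Lemma 4.1 on the final pieces:

$$\begin{aligned}|\mathcal P_2^{\xi_2}(S)|&\lesssim h\tau\sum_{p=1}^N\big(\tau_p^\theta h^{2b-1}+\tau_p^{\theta+2a-1}\big)+\tau|\log h|\big(h^{2\theta/(1-\theta)}+h^{2a+\theta}\big)\\&\lesssim\tau^{1+\alpha}h^{2b}+\tau h^{2b'}.\end{aligned}$$

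*Conclusion.* We have shown

$$M_{m+1}(S)\lesssim h\tau^{2a'}+\tau h^{2b'}+\tau^{1+\alpha}h^{2b}.$$

Put $\tau_*=h^{(1-2b')/(1-2a')}$, so that $h\le\tau_*\le h^{1-2b'}$. If $\tau\le\tau_*$, then $\tau^\alpha h^{2b}\le h^{2b'}$, and the last term is absorbed. If $\tau>\tau_*$, cut $S$ into $O(\tau/\tau_*)$ strips of duration at most $\tau_*$. Each contributes $O(h\tau_*^{2a'}+\tau_*h^{2b'})=O(\tau_*h^{2b'})$. This proves $H(a',b')$. ∎

## 5. Construction of the perturbation

We turn to Proposition 2.4. Replacing $\Psi$ by $\mu\Psi(t/\mu,x/\mu)$, we may assume $\mu=1$. The spatial period is then some $2\pi L$ with $L\geq1$, and no constant below depends on $L$. By (1.2), we can rescale the eigenvectors analytically so that, near $\bar U$,

$$l_1\cdot D^2F(r_2,r_2)=l_2\cdot D^2F(r_1,r_1)=4.$$

We write $\bar r_i=r_i(\bar U)$ and $\Delta=\lambda_2-\lambda_1$. Constants are chosen in the order $c_0$, $\varrho$, $\varepsilon_*$, each sufficiently small.

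### 5.1. Cutoffs and localization of the error

All cutoffs are functions of $t$ in the Gevrey class of order 2. Choose $\zeta$ supported in $(-2,0)$, with $\sum_{p\in\mathbb Z}\zeta(t-p)=1$. Choose $\chi_1,\chi_2,\chi_3$ supported in $(0,1)$, with $\chi_{j+1}=1$ on $\operatorname{supp}\chi_j$. Choose $\chi_0$ equal to $1$ for $t\le0$ and to $0$ for $t\ge1$, with $\chi_1=1$ on $\operatorname{supp}\chi_0'$.

Let $\mathcal N$ be the set of $p\in\mathbb Z$ for which $\operatorname{supp}\zeta(\cdot-p)$ meets $I$. For $p\in\mathcal N$ we call $[p,p+1]$ a *window*. The function

$$f=\varepsilon^{-2}R+\sum_{p\in\mathcal N}\chi_2^2(t-p)\,\big(r_2(U)-\bar r_2\big)$$

is $O_1(\varrho)$ and vanishes for $t\notin I$. Solve

$$\partial_tZ_p+DF(U)\partial_xZ_p=-\zeta(t-p)f\quad\text{for }t\le p+1,\qquad Z_p=0\quad\text{for }t\le p-2.$$

Lemma A.1, applied to the components $l_i(U)\cdot Z_p$, gives $Z_p=O_1(\varrho)$. Define

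$$\tilde\Psi=\Psi+\varepsilon^2\sum_{p\in\mathcal N}\Big(\chi_0(t-p)Z_p-\int_{-\infty}^{t-p}\big(\chi_2^2\bar r_2+c_0\chi_1^2\bar r_1\big)\Big).$$

Then $\tilde U=U+O_1(\varepsilon^2)$. By Taylor's formula, the new error $\tilde R$ is $O_1(\varepsilon^4)$ outside the windows. In the window $[p,p+1]$, with all cutoffs evaluated at $t-p$,

$$\tilde R=-\varepsilon^2\big(\chi_2^2r_2(U)+c_0\chi_1^2\bar r_1-\chi_0'Z_p\big)+O_1(\varepsilon^4).$$

With $l_i=l_i(U)$, define the weights

$$d_1=\chi_2\sqrt{1+c_0\chi_1^2\,l_2\cdot\bar r_1-\chi_0'\,l_2\cdot Z_p},\qquad d_2=\chi_1\sqrt{c_0\,l_1\cdot\bar r_1-\chi_0'\,l_1\cdot Z_p}.$$

For $\varrho\ll c_0$, the radicands are at least $\frac12$ and $\frac{c_0}2$, respectively. So $d_i=O_1(1)$, and $\|d_2\|_{C^1}\le C\sqrt{c_0}$ with $C$ independent of $c_0$. Since the cutoffs are nested,

$$\tilde R=-\varepsilon^2\big(d_2^2\,r_1(\tilde U)+d_1^2\,r_2(\tilde U)\big)+O_1(\varepsilon^4).\tag{5.1}$$

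All further perturbations are supported inside the windows, so we work in one window.

### 5.2. Definition of the phases

Let $v$ be a bounded function with $\nabla v=O_{\mu'}(1)$, where $\mu'\ge1$. Given a frequency $\Lambda'\geq1$, choose $k_0\in[1,2]$ with $\Lambda'k_0L\in\mathbb Z$. The *phase with speed $v$* is the solution of

$$\partial_t\phi+\chi_3v\,\partial_x\phi=0,\qquad\phi(p,x)=k_0x.$$

Then $e^{i\Lambda'\phi}$ has period $2\pi L$ in $x$. The wave number $k=\partial_x\phi$ solves $\partial_tk+\chi_3v\,\partial_xk=-\chi_3(\partial_xv)k$. Hence $C^{-1}\le k\le C$. Lemma A.1, applied to $k-k_0$, gives $\nabla\phi=O_{\mu'}(1)$. On $\operatorname{supp}\chi_2$ we have $\partial_t\phi=-vk$.

### 5.3. Definition of building blocks

In the next lemma $U$ is a parameter near $\bar U$, and $y=(y_1,y_2)$ are angle variables.

**Lemma 5.1.** *Let $k_1,k_2>0$, and let $d=(d_1,d_2)$, where $d_2=0$ if the second field is genuinely nonlinear. There are functions $\nu_i(U,d)$ and*

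$$\Theta=\sum_{j=1}^3\varepsilon^j\Theta_j(U,d,k,y)$$

*such that, with $v_i=\lambda_i(U)+\varepsilon^2\nu_i$ and $V=\sum_ik_i\partial_{y_i}\Theta$,*

$$F(U+V)-F(U)-\sum_iv_ik_i\partial_{y_i}\Theta=\varepsilon^2(d_2^2r_1+d_1^2r_2)+\varepsilon^4\mathcal E.\tag{5.2}$$

*The $\Theta_j$ are trigonometric polynomials in $y$ which vanish for $d=0$. The functions $\nu_i,\Theta_j,\mathcal E$ are analytic in all their arguments.*

*Proof.* Put $\mathcal A=\sum_ik_i(DF-\lambda_i)\partial_{y_i}$. Then

$$l_1\cdot\mathcal A\Theta=-\Delta\,k_2\,\partial_{y_2}(l_1\cdot\Theta),\qquad l_2\cdot\mathcal A\Theta=\Delta\,k_1\,\partial_{y_1}(l_2\cdot\Theta).$$

So $\mathcal A\Theta=g$ is solvable if $l_1\cdot g$ has zero mean in $y_2$ and $l_2\cdot g$ has zero mean in $y_1$. We take the primitives with zero mean. Write $V_j=\sum_ik_i\partial_{y_i}\Theta_j$.

*First order.* Take $\Theta_1=\sum_id_ik_i^{-1}\sin y_i\,r_i$. Then $\mathcal A\Theta_1=0$ and $V_1=\sum_id_i\cos y_i\,r_i$.

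*Second order.* For a linearly degenerate field, $l_i\cdot D^2F(r_i,r_i)=r_i\cdot\nabla\lambda_i=0$, and so $D^2F(r_i,r_i)=4r_{3-i}$. The equation for $\Theta_2$ is therefore

$$\mathcal A\Theta_2=-d_1^2\cos2y_1\,r_2-d_2^2\cos2y_2\,r_1-d_1d_2\cos y_1\cos y_2\,D^2F(r_1,r_2).$$

It is solvable, and

$$V_2=\frac{d_2^2\cos2y_2\,r_1-d_1^2\cos2y_1\,r_2}{\Delta}+d_1d_2\big(\cos y_1\cos y_2\,W(U)+\sin y_1\sin y_2\,W'(U,k)\big)$$

for some vectors $W,W'$. Note that $W$ does not depend on $k$.

*Third order.* We need

$$\mathcal A\Theta_3=\sum_i\nu_id_i\cos y_i\,r_i-D^2F(V_1,V_2)-\tfrac16D^3F(V_1,V_1,V_1).$$

The mean in $y_2$ of $l_1\cdot\big(D^2F(V_1,V_2)+\frac16D^3F(V_1,V_1,V_1)\big)$ has the form

$$\Gamma\,d_1^3\cos^3y_1+\nu_1(U,d)\,d_1\cos y_1,\qquad\Gamma=\tfrac16\,l_1\cdot D^3F(r_1,r_1,r_1)-\tfrac2\Delta\,l_1\cdot D^2F(r_1,r_2).$$

Here $\nu_1$ is quadratic in $d$ and independent of $k$. We take this as the definition of $\nu_1$.

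It remains to show that $\Gamma=0$. Write the first wave curve through $U$ as $U_s=U+sr_1+(cs^2+O(s^3))r_2$. Linear degeneracy gives $F(U_s)-F(U)=\lambda_1(U_s-U)$. The $l_2$-component at order $s^2$ gives $c=-2/\Delta$. The $l_1$-component at order $s^3$ then gives $\Gamma=0$.

The condition on the $l_2$-component is symmetric if the second field is linearly degenerate. It holds trivially if $d_2=0$. Taylor's formula in $\varepsilon$ gives the remainder. ∎

## 6. Estimates on the new Reynolds error

### 6.1. Adding linearly degenerate waves

Let $1\le\mu'\le\varepsilon^{-1}$ and $\Lambda\ge\mu'/\varepsilon$. Suppose that $(\hat\Psi,\hat R)$ has $\hat U$ near $\bar U$, $\nabla\hat U=O_{\mu'}(1)$, and

$$\hat R=-\varepsilon^2\big(\hat d_2^2\,r_1(\hat U)+\hat d_1^2\,r_2(\hat U)\big)+O_{\mu'}(\varepsilon^4).\tag{6.1}$$

Suppose also that $\hat d=O_{\mu'}(1)$ is supported in $\operatorname{supp}\chi_2$ and is admissible in Lemma 5.1.

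The speeds $v_i(\hat U,\hat d)$ have gradients $O_{\mu'}(1+\varepsilon^2\mu')=O_{\mu'}(1)$. Let $\phi_i$ be the corresponding phases for the frequency $\Lambda$, and let $k_i=\partial_x\phi_i$. Put

$$\Psi'=\hat\Psi+\Lambda^{-1}\Theta(\hat U,\hat d,k,\Lambda\phi_1,\Lambda\phi_2).$$

When a derivative falls on $(\hat U,\hat d,k)$, it produces a term $O_\Lambda(\varepsilon\mu'/\Lambda)$. When it falls on the phases, it produces the terms in (5.2). Hence (5.2) and (6.1) give

$$U'-\hat U=O_\Lambda(\varepsilon),\qquad R'=O_\Lambda\Big(\varepsilon^4+\frac{\varepsilon\mu'}\Lambda\Big),\qquad|\Psi'-\hat\Psi|\lesssim\varepsilon^2.\tag{6.2}$$

If both fields are linearly degenerate, we apply this to (5.1), with $\hat\Psi=\tilde\Psi$ and $\mu'=1$. This proves Proposition 2.4 in that case.

### 6.2. Adding a genuinely nonlinear wave

Let the second field be genuinely nonlinear. We first remove the $r_1$-component of (5.1) by a wave of the second family. Its self-interaction is as large as the error itself, but it points along $r_2$. So a wave of the first family can remove it afterwards.

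Let $\phi$ be the phase with speed $\lambda_2(\tilde U)$ for the frequency $\varepsilon^{-1}$, and let $k=\partial_x\phi$. All coefficients below are evaluated at $\tilde U$. Put

$$\hat\Psi=\tilde\Psi+\varepsilon\sum_{j=1}^3\varepsilon^j\,\Xi_j(t,x,\phi/\varepsilon),\qquad\Xi_1(t,x,y)=k^{-1}d_2\sin y\,r_2.$$

The correctors $\Xi_2,\Xi_3$ will be parallel to $r_1$, with zero mean in $y$. Let $\mathcal L=\partial_t+DF(\tilde U)\partial_x$ act on the variables $(t,x)$ only. Put

$$V_1=d_2\cos y\,r_2,\qquad V_2=k\,\partial_y\Xi_2+\partial_x\Xi_1.$$

Then $\hat U=\tilde U+\varepsilon V_1+\varepsilon^2V_2+O_{1/\varepsilon}(\varepsilon^3)$ and $\hat R=\varepsilon^2E_2+\varepsilon^3E_3+O_{1/\varepsilon}(\varepsilon^4)$, where

$$\begin{aligned}E_2&=-\Delta\,k\,\partial_y\Xi_2+\mathcal L\Xi_1+\tfrac12D^2F(V_1,V_1)-d_2^2r_1-d_1^2r_2,\\E_3&=-\Delta\,k\,\partial_y\Xi_3+\mathcal L\Xi_2+D^2F(V_1,V_2)+\tfrac16D^3F(V_1,V_1,V_1).\end{aligned}$$

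We have $l_1\cdot\frac12D^2F(V_1,V_1)-d_2^2=d_2^2\cos2y$. So we can choose $\Xi_2$, a combination of $\cos y$ and $\sin2y$, with $l_1\cdot E_2=0$.

Then $V_2$ and $E_2$ are combinations of $1$, $\sin y$ and $\cos2y$. Their products with $\cos y$ have zero mean, and so do $\mathcal L\Xi_2$ and $\cos^3y$. We can therefore choose $\Xi_3$ with

$$l_1\cdot E_3+\big((V_1\cdot\nabla)l_1\big)\cdot E_2=0.$$

All $\Xi_j$ are supported in $\operatorname{supp}\chi_1$, and have uniformly bounded Gevrey norms in $(t,x,y)$.

These choices give $l_1(\hat U)\cdot\hat R=O_{1/\varepsilon}(\varepsilon^4)$. Thus

$$\hat R=-\varepsilon^2\rho\,r_2(\hat U)+O_{1/\varepsilon}(\varepsilon^4),\qquad\rho=-l_2(\hat U)\cdot(E_2+\varepsilon E_3).$$

The function $\rho-d_1^2$ is $O_{1/\varepsilon}(1)$ and is supported in $\operatorname{supp}\chi_1$. On that set $\chi_2=1$ and $d_1^2\ge\frac12$. Moreover, $|\rho-d_1^2|\le C\sqrt{c_0}+O(\varepsilon)\le\frac14$. So $\rho=\hat d_1^2$, with $\hat d_1=O_{1/\varepsilon}(1)$ supported in $\operatorname{supp}\chi_2$.

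Finally, $\hat U-\tilde U=O_{1/\varepsilon}(\varepsilon)$, so $\nabla\hat U=O_{1/\varepsilon}(1)$. Section 6.1 now applies with $\hat d_2=0$, $\mu'=\varepsilon^{-1}$ and $\Lambda=\varepsilon^{-4}$. By (6.2), $R'=O_\Lambda(\varepsilon^4)$. Apart from a function of $t$, each change of the potential was $O(\varepsilon^2)$ and was supported in $I+3$. This completes the proof of Proposition 2.4. ∎

## 7. Proof of the main theorems

### 7.1. Proof of Theorem 1.2

We may assume $\alpha_*<\alpha\le\frac14$. Put $a_*=\frac12-\frac\alpha4$. For $a=a_*$, Proposition 2.2(i) has $\bar a>\frac12$. So assertion 1 follows once we prove $H(a_*,a_*)$ near each interior point. We start from $H(\alpha,\alpha)$.

*Two linearly degenerate fields.* Since $\alpha>3-2\sqrt2$, we have $(1+\alpha)^2<8\alpha$. Hence $2a^2-(1+\alpha)a+\alpha>0$ for all $a$, which means $\frac\alpha{1+\alpha-2a}>a$. So $\bar a-a$ is bounded below by a positive constant on $[\alpha,a_*]$. Finitely many applications of Proposition 2.2(i) give $H(a_*,a_*)$.

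*One genuinely nonlinear field.* The inequality $a<\frac\alpha{1+\alpha-2b}$ is equivalent to

$$b>B(a):=\tfrac12\Big(1+\alpha-\frac\alpha a\Big).$$

We have $B(a)<\frac12$. Also, $B(a)<\frac a{1-a}$ is equivalent to

$$(3+\alpha)a^2-(1+2\alpha)a+\alpha>0.$$

This holds for all $a$, because the discriminant is $1-8\alpha<0$.

For small $\delta>0$, the function $b(a)=\max\{a,B(a)+\delta\}$ therefore satisfies $b(\alpha)=\alpha$ and

$$B(a)<b(a)<\min\Big\{\frac a{1-a},\frac12\Big\}\qquad\text{on }[\alpha,a_*].$$

Along this compact path, the strict inequalities in Proposition 2.2(ii) hold for $(a',b')=(a,b)$. By uniform continuity, we can pass from $H(a,b(a))$ to $H(a',b(a'))$ in steps $a'-a$ of a fixed size. After finitely many steps we obtain $H(a_*,b(a_*))$, and hence $H(a_*,a_*)$.

Assertion 2 now follows from Lemma 3.3 with $\sigma<\alpha$, and from Lemma 3.4.

*Uniqueness.* Let $U$ and $\tilde U$ be two solutions which agree at some time, say $t=0$. By compactness and continuation in time, it suffices to show that they agree near each point $(0,x_0)$, for $t\ge0$. There both take values in a set $Q$ on which $\max\lambda_1<\min\lambda_2$. Assertions 1 and 2 extend to $t=0$ by continuity.

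Let $P=(t,x)$ be close to $(0,x_0)$, with $t>0$. Draw backward 1- and 2-characteristics of $U$ from $P$, ending at $x_1$ and $x_2<x_1$. Then

$$w(U(P))=\xi:=\big(w_1(U^0(x_1)),\,w_2(U^0(x_2))\big).$$

Let $\eta$ and $\hat\eta$ be the entropies given by (3.1) with data $(g_1,g_2)=(1,0)$ and $(\lambda_1(\xi_1,\cdot),0)$. Formula (2.1) on the characteristic triangle gives

$$t=\int_{x_2}^{x_1}\eta(U^0)\,dx,\qquad x-x_1=\int_{x_2}^{x_1}\hat\eta(U^0)\,dx.$$

Now issue a 1-characteristic of $\tilde U$ from $x_1$ and a 2-characteristic of $\tilde U$ from $x_2$. They meet at a nearby point $\tilde P$, where $w(\tilde U(\tilde P))=\xi$. The same two formulas hold for $\tilde P$, and their right-hand sides depend only on $U^0$, $x_1$ and $x_2$. So $\tilde P=P$, and $\tilde U(P)=U(P)$. ∎

### 7.2. Proof of Theorem 1.3

We first choose sequences $\varepsilon_q,\Lambda_q,\mu_q$, with $\Lambda_q$ admissible in Proposition 2.4, such that

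$$\mu_{q+1}=K\Lambda_q\mu_q,\qquad K\Big(\varepsilon_q^4+\frac{\varepsilon_q}{\Lambda_q}\Big)\le\varrho\varepsilon_{q+1}^2,\qquad\mu_0\ge\varepsilon_0^{-1}.\tag{7.1}$$

We also require $\sum_q\varepsilon_q\mu_{q+1}^\alpha$ and $\sum_q\mu_q^{-1}$ to be as small as we please.

*Two linearly degenerate fields.* It suffices to treat $\alpha=3-2\sqrt2$. Then $z=1+1/\sqrt2$ is a root of $2\alpha z^2-(1+\alpha)z+1$. For small $\delta,\kappa>0$ and large $X$, put

$$\mu_q=\kappa^{q+6}X^{z^q},\qquad\varepsilon_q=\delta^{q+1}\mu_{q+1}^{-\alpha},\qquad\Lambda_q=\frac{\mu_{q+1}}{K\mu_q}.$$

The powers of $X$ cancel in the critical ratio. Since $6\alpha>1$,

$$\frac{\varepsilon_q}{\Lambda_q\varepsilon_{q+1}^2}=K\delta^{-q-3}\kappa^{\alpha(q+9)-1}\le K\Big(\frac{\kappa^\alpha}\delta\Big)^{q+3}.$$

Given $\delta$, choose $\kappa$ so that this is at most $\varrho/(2K)$. The conditions $K\varepsilon_q^4\le\frac\varrho2\varepsilon_{q+1}^2$, $\Lambda_q\ge\varepsilon_q^{-1}$ and $\mu_0\ge\varepsilon_0^{-1}$ hold for large $X$, because $z<2$ and $\alpha z<z-1<1$. Finally, $\sum_q\varepsilon_q\mu_{q+1}^\alpha\le2\delta$.

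*One genuinely nonlinear field.* Put

$$\varepsilon_{q+1}=(2K/\varrho)^{1/2}\varepsilon_q^2,\qquad\Lambda_q=\varepsilon_q^{-4},\qquad\mu_0=\varepsilon_0^{-4},$$

and define $\mu_q$ by (7.1). Then $\mu_{q+1}\le C^{q+1}\varepsilon_q^{-8}$. For $\alpha<\frac18$, both sums tend to zero with $\varepsilon_0$.

*The starting tuple and the limit.* Let $g\not\equiv0$ be a Gevrey cutoff supported in $[T/3,2T/3]$. Put

$$\Psi_0=\bar Ux-F(\bar U)t+\varepsilon_0^{5/2}g(t)\sin x\;\bar r_1.$$

Then $\|U_0-\bar U\|_{\mu_0}+\|R_0\|_{\mu_0}\le C\varepsilon_0^{5/2}$, which is less than $\varrho\varepsilon_0^2$ for small $\varepsilon_0$.

Apply Proposition 2.4 repeatedly. The hypothesis on $R_q$ is preserved by (7.1). The hypothesis on $U_q$ is preserved because $\|\cdot\|_\mu$ decreases with $\mu$ and $\sum_q\varepsilon_q$ is small. Interpolation gives

$$\|U_{q+1}-U_q\|_{C^\alpha}\le C\varepsilon_q\mu_{q+1}^\alpha.$$

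So $U_q$ converges in $C^\alpha$ to a limit $U$ close to $\bar U$. Since $R_q\to0$ uniformly, $U$ is a weak solution. It equals $\bar U$ near $t=0$ and $t=T$, because $\sum_q3/\mu_q<T/3$.

Modulo functions of $t$, the total change of the potential is at most $K\sum_q\varepsilon_q^2/\mu_q\le C\varepsilon_0^3$. This is much smaller than $\varepsilon_0^{5/2}$, so $U\not\equiv\bar U$. As $\|U-\bar U\|_{C^\alpha}$ can be made arbitrarily small, there are infinitely many such solutions.

The spatial mean of $U$ is always $\bar U$. For a strictly convex entropy, Jensen's inequality gives $\int\eta(U(t))\,dx>\int\eta(\bar U)\,dx$ whenever $U(t)\not\equiv\bar U$. So this entropy is not conserved. ∎

## Appendix A. Gevrey norms

The definition and Leibniz' rule give

$$\|fg\|_\mu\le\|f\|_\mu\|g\|_\mu,\qquad\|\nabla f\|_{2\mu}\le C\mu\|f\|_\mu,\qquad\|f\|_{C^\alpha}\le C\mu^\alpha\|f\|_\mu\quad(\mu\geq1).$$

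We also use the stability of Gevrey classes under composition [18]. If $|\nabla^jg|\le C^{j+1}(j!)^2$ on the range of $f$, and $\nabla f=O_\mu(\mu)$, then $g\circ f=O_\mu(1)$. By scaling, this reduces to the case $\mu=1$.

**Lemma A.1.** *Let $Z=(Z_1,\dots,Z_l)$, $l\le2$, be a smooth solution, periodic in $x$, of*

$$\partial_tZ_i+v_i\partial_xZ_i=(\mathcal BZ+f)_i$$

*on a time interval of length at most $3$. Suppose that $Z$ vanishes near the initial time $t_0$. If $\nabla v_i=O_\mu(1)$, $\mathcal B=O_\mu(1)$ and $f=O_\mu(Y)$, then $Z=O_\mu(Y)$.*

*Proof.* Let $z_j(t)$ be the largest supremum norm at time $t$ of the space-time derivatives of order $j$ of the $Z_i$. Differentiate the equation $j$ times and integrate along characteristics. The commutator with $v_i\partial_x$ is bounded by

$$\sum_{p+m=j,\ m\ge1}\binom j{p+1}\|\nabla^{p+1}v\|_{L^\infty}\,z_m,\qquad\text{and}\qquad\binom j{p+1}\frac{(p!\,m!)^2}{(j!)^2}\le m.$$

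Put $\mathcal Z=\sum_{j\le N}\rho^jz_j/(j!)^2$, where $\rho(t)=(C_1\mu)^{-1}e^{-C_1(t-t_0)}$. For large $C_1$, we obtain for almost every $t$

$$\mathcal Z'\le(C-C_1)\sum_{j\le N}\frac{j\rho^jz_j}{(j!)^2}+C\mathcal Z+CY\le C\mathcal Z+CY.$$

The constants do not depend on $N$, and $\mathcal Z(t_0)=0$. So $z_j\le CY(C\mu)^j(j!)^2$ for every $j$. ∎

## Appendix B. Conservation law form of the examples

*Proof of Corollary 1.4.* Put $U_1=u_x$ and $U_2=u_t/\sqrt{1+u_x^2-u_t^2}$. Then (1.3) is equivalent to (1.1) with

$$F=-(\partial_{U_2}\mathcal H,\ \partial_{U_1}\mathcal H),\qquad\mathcal H=\sqrt{(1+U_1^2)(1+U_2^2)}.$$

The function $u$ is recovered from $u(0,\cdot)$ and $u_t=\partial_{U_2}\mathcal H$. Write $U_j=\tan\varphi_j$ with $|\varphi_j|<\pi/2$. The speeds are

$$\lambda_1=-\cos(\varphi_1-\varphi_2)<\lambda_2=\cos(\varphi_1+\varphi_2).$$

The corresponding wave curves are $\varphi_1\mp\varphi_2=\text{const}$. So both fields are linearly degenerate. Along these curves,

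$$\frac{d^2U_2}{dU_1^2}=\frac{2(1+U_2^2)(U_2\mp U_1)}{(1+U_1^2)^2}.$$

Hence (1.2) holds exactly when $U_1^2\ne U_2^2$, that is, when $u_x^2\ne u_t^2$. Apply Theorems 1.2 and 1.3. ∎

An example with critical exponent $\frac18$ is given, near $w=(0,1)$, by

$$U=\big(w_1+\tfrac12w_2^2,\ w_2+\tfrac12w_1^2\big),\qquad F=\big(\tfrac13w_2^3,\ \tfrac12w_2^2\big).$$

Its speeds are $\lambda_1=0$ and $\lambda_2=w_2$, and its wave curves are parabolas.
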